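\documentclass[12pt]{article}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title{\bf Principal minors and hitting sets \\ of size $n^{O((\log\log n)^2)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We construct $n^{O((\log\log n)^2)}$ explicit linear forms with no common
zero on the projective variety of principal minors of $n{\times}n$-matrices.
They are evaluations, and they form a hitting set for read-once determinants
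in characteristic zero. The bound of Gurjar and Thierauf for this problem is
$n^{O(\log n)}$. As a consequence, the projective principal minor assignment
problem with an evaluation oracle is solved deterministically in almost
polynomial time.
\end{abstract}

\section{Introduction}

The principal minors of an $n{\times}n$-matrix $A$ are the coefficients of
the polynomial $\det(A\diag(x)+I)$. The assignment problem of Holtz and
Schneider \cite{HSn} asks which vectors of length $2^n$ arise in this way.
Its projective version concerns the coefficient vectors of the non-zero
polynomials
\begin{equation}\label{eq:rod}
 f(x_1,\ldots,x_n)\,=\,\det\bigl(A\diag(x)+B\bigr),
 \qquad A,B\in\C^{n\times n}.
\end{equation}
Lin and Sturmfels \cite{LS} proved that these vectors form a closed
subvariety $\mathcal V_n\subset\PP^{2^n-1}$, and they found equations for
$\mathcal V_4$. Al Ahmadieh and Vinzant \cite{AV} showed that no finite
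list of equations suffices, up to symmetry, for all $n$.

The dimension of $\mathcal V_n$ is only $n^2-n+1$. The relations among the
minors are therefore so strong that $n^2-n+2$ general values of $f$ cannot
all vanish. Our aim is to replace the general points by explicit ones.
In complexity theory the polynomials (\ref{eq:rod}) are known as
\emph{read-once determinants}, and a set of points on which none of them
vanishes identically is a \emph{hitting set}. Such a set decides the
existence of a perfect matching in a bipartite graph, or of a common base
of two linear matroids, from the values of a determinant alone.
Gurjar and Thierauf \cite{GT}, extending \cite{FGT}, constructed a hitting
set of size $n^{O(\log n)}$. Their construction underlies the recent
applications in \cite{ACG, GRSZ}.

A \emph{pencil} over a field $k$, in the variables indexed by
$E\subseteq[n]$, will mean a matrix of arbitrary format
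$$ M(x)\,=\,M_0+\sum_{i\in E}x_i\,u_iv_i^T, $$
where the matrix $M_0$ and the vectors $u_i,v_i$ have entries in $k$.
Its minors have degree at most one in each variable. Hence the substitution
$x_i=t^{2^{i-1}}$ preserves its rank, at the price of exponential degree.
Our main result achieves the same with a curve of almost polynomial degree.

\begin{thm}\label{thm:main}
There is a curve $a(t)\in\Q[t]^n$ of degree $D\le n^{O((\log\log n)^2)}$,
computable in deterministic time $n^{O((\log\log n)^2)}$, such that
$$ \rk M(a(t))\,=\,\rk M(x) $$
for every pencil $M$ over every field of characteristic zero. In particular,
every such pencil attains its maximal rank at one of the points
$a(0),\ldots,a(nD)$.
\end{thm}

Thus $O(\log n\,(\log\log n)^2)$ bits select a point that works for a given
pencil. The dimension count shows that $\Omega(\log n)$ bits are necessary,
while \cite{GT} uses $O(\log^2n)$. Combined with the closure theorem of
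\cite{LS}, this gives an explicit Noether normalization in the sense of
Mulmuley \cite{Mu}, of almost polynomial size.

\begin{thm}\label{thm:noether}
The linear forms $f\mapsto f(a(j))$, for $0\le j\le nD$, define a finite
morphism $\mathcal V_n\to\PP^{nD}$. All $2^n$ principal minors of a matrix
$A$ of indeterminates are integral over the ring generated over $\C$ by the
$nD+1$ determinants $\det(A\diag(a(j))+I)$.
\end{thm}

Aravind, Chatterjee, Ghosh, Gurjar, Raj and Saha \cite{ACG} recover a
representation (\ref{eq:rod}) from values of $f$ in randomized polynomial
time, or in deterministic quasi-polynomial time. Our curve speeds up the
deterministic version. As in their paper, arithmetic operations and square
roots count as basic steps.

\begin{thm}\label{thm:learn}
Given an oracle that evaluates a polynomial of the form {\rm(\ref{eq:rod})},
one can deterministically find matrices $A,B$ representing it in
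$n^{O((\log\log n)^2)}$ steps.
\end{thm}

The proof does not isolate a monomial, as \cite{FGT,GT} do. We study curves
that lose rank at most $\varepsilon$ per variable, and we show that
$\varepsilon$ can be nearly squared by combining two copies of such a curve.
About $\log\log n$ rounds then bring $\varepsilon$ below $1/n$.
Section~2 shows how to move a common base of two matroids into a sparse
pseudorandom set. In Section~3 we prove that the kernels of a pencil along
a curve of small loss satisfy the hypothesis needed for this.
Theorem~\ref{thm:main} is proved in Section~4, and Theorems~\ref{thm:noether}
and~\ref{thm:learn} in Section~5. Related work and the limits of the method
are discussed in Remark~\ref{rem:related}.

Throughout, pencils and linear matroids are taken over fields of
characteristic zero, logarithms are binary, $n\ge4$, and
$\nu=\lceil\log n\rceil$.

\section{Samples and Common Bases}

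Let $U$ and $V$ be matroids of the same rank $r$ on a subset $E$ of $[n]$.
We write $p(X)=\sum_{i\in X}p_i$. The following classical results can be
found in \cite{Sch}.

\begin{enumerate}
\item[(E1)] (Edmonds) The largest common independent subset of
$S\subseteq E$ has size $\min_{X\subseteq S}(\rk_U X+\rk_V(S\setminus X))$.
\item[(E2)] (Edmonds) The two base polytopes intersect in the convex hull of
the common bases. This hull contains a point with all coordinates
$\le\theta$ if and only if $\,\rk_UX+\theta|Y|+\rk_VZ\ge r\,$ for all
partitions $E=X\sqcup Y\sqcup Z$.
\item[(F)] (Frank) If a common base $B$ minimizes an integer cost function,
then that function is a sum $\alpha+\alpha'$ of integer functions such that
$B$ is an $\alpha$-minimal base of $U$ and an $\alpha'$-minimal base of $V$.
\end{enumerate}
Recall also that a base $B$ is $\alpha$-minimal if and only if, for every
$\tau$, the set $\{i:\alpha_i\le\tau\}$ is spanned by its intersection
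with $B$.

Our samples come from a standard hash family. Fix a power of two $q$ and a
number $0<\beta\le1$. Let $Q$ be the least power of two with
$Q\ge q\nu/\beta$, and let $H$ be an additive subgroup of index $q$ in
$\F_Q$. For $i\in[n]$ let $g_i$ be the polynomial of degree $<\nu$ whose
coefficients are the binary digits of $i-1$. We define $\mathcal S(q,\beta)$
to be the list of the $Q^3\le(2q\nu/\beta)^3$ sets
$$ S\,=\,\{\,i\in[n]\,:\,\lambda g_i(\sigma)+\mu\in H\,\},
\qquad \lambda,\mu,\sigma\in\F_Q. $$
Let $S$ be drawn uniformly from this list, and let $i\ne j$. For fewer than
$\nu$ values of $\sigma$ we have $g_i(\sigma)=g_j(\sigma)$. Given any other
value, the events $i\in S$ and $j\in S$ are independent. Hence
\begin{equation}\label{eq:pair}
 \Pr[i\in S]=1/q \qquad\hbox{and}\qquad \Pr[i,j\in S]\le(1+\beta)/q^2 .
\end{equation}
In a matroid on $E$ we write $S$ for $S\cap E$. The \emph{deficiency}
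$\df(S)$ is $r$ minus the size of a largest common independent subset of $S$.

\begin{lem}\label{lem:moment}
Let $U$ be a linear matroid whose base polytope contains a point $p$ with all
coordinates $\le\theta$, and draw $S$ from $\mathcal S(q,\beta)$. Then
$$ \EE\,\rk_US\,\ge\, r/(1+q\theta+\beta). $$
If $p$ also lies in the base polytope of a linear matroid $V$, then
$$ \EE\,\df(S)\,\le\,3r\sqrt{q\theta+\beta}. $$
\end{lem}

\begin{proof}
A finitely generated field of characteristic zero embeds in $\C$, so $U$ is
represented by an $r$-dimensional subspace of $\C^E$. The moment map sends a
subspace to the diagonal of its orthogonal projector. By \cite{GGMS}, it maps
the closure of the $(\C^*)^E$-orbit of our subspace onto the base polytope.
Take a preimage of $p$, and let $e_i\in\C^r$ be the columns of a matrix whose
rows are an orthonormal basis of it. Ranks can only drop in a limit, so
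$$ \sum_{i\in E} e_ie_i^*=I,\qquad |e_i|^2=p_i,\qquad
\dim{\rm span}\{e_i:i\in X\}\le\rk_UX \quad (X\subseteq E). $$
Put $G=q\sum_{i\in S}e_ie_i^*$ and $\xi_i=q1_S(i)-1$. By (\ref{eq:pair}) we
have $\EE\,G=I$, $\EE\,\xi_i^2\le q$, and $\EE\,\xi_i\xi_j\le\beta$ for
$i\ne j$. Since $\sum_{i,j}|e_i^*e_j|^2=r$, the Frobenius norm satisfies
\begin{equation}\label{eq:frob}
 \EE\,\|G-I\|^2\,=\,\sum_{i,j}\EE(\xi_i\xi_j)\,|e_i^*e_j|^2
 \,\le\, q\sum_ip_i^2+\beta r\,\le\,(q\theta+\beta)r .
\end{equation}
The inequality $2y-y^2\le1$, applied to the non-zero eigenvalues of $cG$,
gives $\rk_US\ge\rk G\ge2c\tr G-c^2\|G\|^2$. Taking expectations with
$c=1/(1+q\theta+\beta)$ proves the first claim.

For $X\subseteq S$ let $\Pi$ be the orthogonal projector onto the span of
$\{e_i:i\in X\}$. By the Cauchy--Schwarz inequality,
\begin{align*}
 q\,p(X)\,&\le\,\tr(\Pi G)\,\le\,\rk_UX+\sqrt r\,\|G-I\|,\\
 q\,p(S)\,&=\,\tr G\,\ge\, r-\sqrt r\,\|G-I\|.
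\end{align*}
The analogous matrix $G'$ for $V$ bounds $q\,p(S\setminus X)$ in the same way.
Now (E1) gives $\df(S)\le\sqrt r\,(2\|G-I\|+\|G'-I\|)$, and we conclude
using (\ref{eq:frob}).
\end{proof}

A large common independent set need not be close to any common base, because
augmenting paths can be long. What we shall need is a bound on
$$ \cost(S)\,=\,\min\{\,|B\setminus S|\,:\,B\hbox{ a common base}\,\}. $$
We call the pair $(U,V)$ \emph{$\theta$-spread} if it has a common base and,
for every subset $R$ of a common base, the convex hull of the common bases of
the contractions $(U/R,V/R)$ contains a point with all coordinates
$\le\theta$. These contractions are then $\theta$-spread as well. Their
common bases are the sets $B\setminus R$, where $B\supseteq R$ is a common
base of $(U,V)$.

\begin{prop}\label{prop:exact}
Let $(U,V)$ be a $\theta$-spread pair of linear matroids of rank $r$, and let
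$0<q\theta\le1$. For $S$ drawn from $\mathcal S(q,q\theta)$ we have
$$ \EE\,\cost(S)\,\le\,11\,\nu\,(q\theta)^{1/4}\,r . $$
\end{prop}

\begin{proof}
Put $\phi=(18q\theta)^{1/4}$ and $\Lambda=4\nu/\phi$. We may assume that
$r\ge1$ and $\phi\le1$. Lemma~\ref{lem:moment} says that
$\EE\,\df(S)\le\phi^2r$. We prove by induction on $r$ that
\begin{equation}\label{eq:induct}
 \EE\,\cost(S)\,\le\,\Lambda\phi^2r+\phi\,r\log r .
\end{equation}
This suffices, as the right side is at most $5\nu\phi r$. If
$\cost(S)\le\Lambda\df(S)$ for all sets $S$, then (\ref{eq:induct}) holds.
Otherwise fix a set $S_0\subseteq E$ with $\cost(S_0)>\Lambda\df(S_0)$.
We use it to split the pair into two smaller pairs.

Let $B$ be a common base minimizing $|B\setminus S_0|$, and write the
indicator function of $E\setminus S_0$ as $\alpha+\alpha'$ according to (F).
For each integer $\tau$ consider the level $B_\tau=\{i\in B:\alpha_i=\tau\}$
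and the sets
$$ X_\tau=\{i:\alpha_i\le\tau\},\qquad
Z_\tau=\{i:\alpha'_i\le-\tau\}=\{i:\alpha_i>\tau\}\cup\{i\in S_0:\alpha_i=\tau\}. $$
Then $B\cap X_\tau$ spans $X_\tau$ in $U$, and $B\cap Z_\tau$ spans $Z_\tau$
in $V$. Since $X_{\tau-1}$ and $Z_\tau$ cover $S_0$, a common independent
subset of $S_0$ has size at most
$$ \rk_UX_{\tau-1}+\rk_VZ_\tau\,=\,r-|B_\tau\setminus S_0|. $$
So $|B_\tau\setminus S_0|\le\df(S_0)$ for every $\tau$. It follows that more
than $\Lambda$ levels are non-empty.

We claim that some non-empty level satisfies
\begin{equation}\label{eq:thin}
 |B_\tau|\,\le\,\phi\cdot\min(|B_{<\tau}|,|B_{>\tau}|).
\end{equation}
Suppose not. At each non-empty level with $|B_{<\tau}|\le|B_{>\tau}|$ we then
have $|B_{\le\tau}|>(1+\phi)|B_{<\tau}|$. As $\log(1+\phi)\ge\phi$, there are
at most $1+\nu/\phi$ such levels. The remaining levels are counted
symmetrically. The total is at most $2+2\nu/\phi\le\Lambda$, which is a
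contradiction.

Fix $\tau$ as in (\ref{eq:thin}), and set $R=B_\tau$, $B^-=B_{<\tau}$ and
$B^+=B_{>\tau}$. All three are non-empty. Let $C^-$ be any common base of the
pair obtained by contracting $R\cup B^+$, and $C^+$ any common base of the
pair obtained by contracting $R\cup B^-$. We show that $C^-\cup R\cup C^+$ is
a common base of $(U,V)$.

The set $R\cup B^-$ spans $X_\tau$ in $U$, and $R\cup B^+$ spans
$E\setminus X_\tau\subseteq Z_\tau$ in $V$. Therefore $C^+$ avoids $X_\tau$,
and $C^-\subseteq X_\tau$. The $U$-independent set $R\cup C^-$ thus lies in
the $U$-span of $R\cup B^-$ and has the same size, so it has the same span.
Exchanging the two sets inside the $U$-base $B^-\cup R\cup C^+$ shows that
$C^-\cup R\cup C^+$ is a $U$-base. Likewise $R\cup C^+$ and $R\cup B^+$ have
the same $V$-span, so it is also a $V$-base.

Consequently, for every $S$, the number $\cost(S)$ is at most $|R|$ plus the
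costs of $S$ in the two contracted pairs. These pairs do not depend on $S$.
Let $r_1\le r_2$ be their ranks, so that $r_1\le r/2$ and $|R|\le\phi r_1$.
By induction,
$$ \EE\,\cost(S)\,\le\,\Lambda\phi^2r+\phi\,(r_1+r_1\log r_1+r_2\log r_2), $$
and this implies (\ref{eq:induct}).
\end{proof}

\section{Good Curves and Their Kernels}

The \emph{loss} of a pencil $M$ at a point $a$ is $\rk M(x)-\rk M(a)$.
A curve $a\in\Q[t]^n$ is \emph{$\varepsilon$-good} if, for every field $k$ of
characteristic zero and every $E\subseteq[n]$, each pencil over $k$ in the
variables $E$ has loss at most $\varepsilon|E|$ at $a(t)$. Here $t$ is an
indeterminate over $k$. The zero curve is $1$-good, and
Theorem~\ref{thm:main} asks for $\varepsilon<1/n$. When bounding the loss we
may assume that $M$ is square and $\det M\ne0$, by passing to a maximal
non-singular submatrix.

All our curves are built by the following operation. For a vector $b$, let
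$b_S$ be the vector that agrees with $b$ on $S$ and is zero elsewhere.

\begin{lem}\label{lem:merge}
Let $a\in\Q[t]^n$ and $b\in\Q[z]^n$ have degrees at most $D,D'\ge1$, and let
$S_1,\ldots,S_F\subseteq[n]$. Suppose that every pencil in variables $E$ has
loss at most $\varepsilon|E|$ at one of the points $a(t)+b(z)_{S_j}$. Then,
for each integer $K\ge1$, there is an explicit $(\varepsilon+2/K)$-good curve
of degree at most $FK^2DD'$.
\end{lem}

\begin{proof}
Let $\chi_i\in\Q[y]$ be the polynomial of degree $<F$ with
$\chi_i(j)=1_{S_j}(i)$ for $1\le j\le F$. At the point with coordinates
$a_i(t)+b_i(z)\chi_i(y)$ the loss of a pencil is at most $\varepsilon|E|$,
as we see by specializing $y$.

Take a maximal non-singular submatrix at this point. Its determinant has
degree at most $D|E|$ in $t$. If its rank drops by $c$ under the substitution
$z=t^N$, then the determinant is divisible by $(z-t^N)^c$. For $N=KD$ we get
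$c\le|E|/K$. After this substitution the coordinates have degree at most
$D'N$ in $t$. The same argument shows that setting $y=t^{N'}$ with $N'=KD'N$
loses at most another $|E|/K$. The resulting curve
$a_i(t)+b_i(t^N)\chi_i(t^{N'})$ has degree at most $FN'$.
\end{proof}

Let $M$ be a square pencil such that $M(a)$ has corank $r$. The linear forms
$w\mapsto v_i^Tw$ on the right kernel of $M(a)$ represent a matroid $V$ on
$E$. The forms $\varphi\mapsto\varphi^Tu_i$ on the left kernel represent a
matroid $U$. We call $(U,V)$ the \emph{kernel pair} of $M$ at $a$. In bases
where $M(a)=\diag(I,0)$, the lower right block of $M(a+x)$ is the
$r{\times}r$-matrix of the bilinear form
\begin{equation}\label{eq:form}
 \sum_{i\in E}x_i\,(\varphi^Tu_i)(v_i^Tw).
\end{equation}
It is the linear part of the Schur complement of the upper left block.
The Cauchy--Binet formula therefore gives, for $|J|=r$,
\begin{equation}\label{eq:cb}
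 (\partial_J\det M)(a)\ne0\quad\Longleftrightarrow\quad
 J\hbox{ is a common base of }U\hbox{ and }V,
\end{equation}
where $\partial_J=\prod_{i\in J}\partial/\partial x_i$. Our first use of the
kernel pair improves $\varepsilon$ by a constant factor. This will start the
recursion.

\begin{prop}\label{prop:start}
From an $\varepsilon$-good curve of degree at most $D$, where
$\varepsilon\le1\le D$, one obtains a $0.99\,\varepsilon$-good curve of
degree at most $D\cdot(\nu/\varepsilon)^{O(1)}$.
\end{prop}

\begin{proof}
Let $a$ be the given curve, and let $q$ be the power of two with
$10\le q\varepsilon<20$. Consider a square pencil $M$ in $m=|E|$ variables
with $\det M\ne0$. We show that its corank at $a(t)+(z,\ldots,z)_S$ is at
most $\frac{39}{40}\varepsilon m$ for some $S\in\mathcal S(q,1)$.
Lemma~\ref{lem:merge} with $K=\lceil200/\varepsilon\rceil$ then completes
the proof.

The corank $r$ of $M(a)$ is at most $\varepsilon m$. We may assume
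$r\ge0.9\,\varepsilon m$, for otherwise it is enough to put $z=0$. Let
$Z\subseteq E$. A kernel vector with $v_i^Tw=0$ for all $i\in Z$ stays in the
kernel when $a_i$ is replaced by $x_i$ for $i\in Z$. Regarding $M$ as a
pencil over $k(x_i:i\in Z)$ in the variables $E\setminus Z$, we see that such
vectors form a space of dimension at most $\varepsilon|E\setminus Z|$. Thus
$\rk_VZ+\varepsilon|E\setminus Z|\ge r$. So $V$ has rank $r$, and by (E2) for
the pair $(V,V)$ its base polytope contains a point with coordinates
$\le\varepsilon$. The same holds for $U$.

Passing from $a$ to $a+(z,\ldots,z)_S$ raises the rank by at least the rank
of (\ref{eq:form}) at $x=1_S$. By Sylvester's inequality, that rank is at
least $\rk_US+\rk_VS-|S\cap E|$. Lemma~\ref{lem:moment} bounds the
expectation of this number from below by
$$ \frac{2r}{2+q\varepsilon}-\frac mq\,\ge\,
\frac{1.8\,\varepsilon m}{1.2\,q\varepsilon}-\frac mq\,=\,\frac m{2q}
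\,\ge\,\frac{\varepsilon m}{40}. \qedhere $$
\end{proof}

The argument above needs a corank close to the maximum $\varepsilon m$.
The next result has no such restriction. It rests on comparing the left and
right kernels at two independent points of the curve.

\begin{prop}\label{prop:spread}
Let $a$ be $\varepsilon$-good, and let $M$ be a square pencil such that
$M(a)$ has corank $r$. If the kernel pair has a common base of size $r$, then
the convex hull of its common bases contains a point with all coordinates
$\le2\varepsilon$.
\end{prop}

\begin{proof}
Fix a partition $E=X\sqcup Y\sqcup Z$. We shall find a partition
$Y=Y_1\sqcup Y_2$ with
\begin{equation}\label{eq:split}
 \rk_V(Z\cup Y_1)\le\rk_VZ+\varepsilon|Y|,\qquad
 \rk_U(X\cup Y_2)\le\rk_UX+\varepsilon|Y| .
\end{equation}
The two left sides add up to at least $r$, since there is a common base of
size $r$. The proposition then follows from (E2).

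Let $W$ be the space of right kernel vectors of $M(a)$ with $v_i^Tw=0$ for
$i\in Z$. Let $W'$ be the space of left kernel vectors with
$\varphi^Tu_i=0$ for $i\in X$. Put $\omega=(v_i^Tw)_{i\in Y}$ and
$\psi=(\varphi^Tu_i)_{i\in Y}$. If $w\in W$ and $\varphi\in W'$ have entries
in $k[t]$, and $t'$ is a second indeterminate, then
\begin{equation}\label{eq:two}
 0\,=\,\varphi(t')^T\bigl[M(a(t))-M(a(t'))\bigr]w(t)
 \,=\,\sum_{i\in Y}\psi_i(t')\bigl(a_i(t)-a_i(t')\bigr)\omega_i(t).
\end{equation}
Multiply vectors coordinatewise. Let $L\subseteq k^Y\oplus k^Y$ be spanned by
the coefficients of the powers of $t$ in all the vectors $(\omega,a\omega)$.
Then (\ref{eq:two}) says that $(-a\psi,\psi)$ is orthogonal to $L$.
Extending scalars as needed, we define
$$ N(x)=\{\omega:(\omega,x\omega)\in L\},\qquad
   N'(x)=\{\psi:(-x\psi,\psi)\in L^\perp\}. $$
These are kernels of pencils over $k$ that involve only the variables in $Y$.
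The maps $w\mapsto\omega$ and $\varphi\mapsto\psi$ send $W$ into $N(a)$ and
$W'$ into $N'(a)$.

Now let $x$ and $x'$ be vectors of indeterminates. Any polynomial vectors
$\omega\in N(x)$ and $\psi\in N'(x)$ satisfy
$\sum_i\psi_i(x')(x_i-x'_i)\omega_i(x)=0$. We differentiate with respect to
$x_j$ and set $x'=x$. The result is $\psi_j(x)\omega_j(x)=0$. Hence there is
a partition $Y=Y_1\sqcup Y_2$ such that all of $N(x)$ vanishes on $Y_1$ and
all of $N'(x)$ vanishes on $Y_2$.

Let $e=\dim N(x)$. Appending the equations $\omega_j=0$ for $j\in Y_1$ does
not change the generic kernel $N(x)$. By semicontinuity, these equations cut
out a subspace of dimension at least $e$ in $N(a)$. On the other hand,
$\dim N(a)\le e+\varepsilon|Y|$ because $a$ is $\varepsilon$-good. So they
impose at most $\varepsilon|Y|$ independent conditions on $N(a)$, and hence
on $W$. This is the first inequality in (\ref{eq:split}). The second follows
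in the same way from $N'$.
\end{proof}

\section{Squaring the Error}

In this section we prove Theorem~\ref{thm:main}. Fix an $\varepsilon$-good
curve $a$ and a square pencil $M$ over $k$ in the variables $E$, with
$f=\det M\ne0$. We study the lowest-order terms of $f$ at $a$. Let
$\mathcal T$ be the family of sets $T\subseteq E$ of minimum size subject to
$\partial_Tf(a)\ne0$.

We first put $f$ in the form (\ref{eq:rod}). Choose $x^0\in k^E$ with
$f(x^0)\ne0$, and let $C$ be the matrix with entries
$C_{ij}=v_i^TM(x^0)^{-1}u_j$. Then
\begin{equation}\label{eq:normal}
 f(x)\,=\,f(x^0)\,\det\bigl(I+C\diag(x-x^0)\bigr).
\end{equation}
So $f$ is the determinant of a matrix with columns $d_i+x_ic_i$, where
$c_i,d_i\in k^E$. For $P\subseteq E$, let $M_P$ be the pencil obtained from
this matrix by replacing the $i$-th column with $c_i$ for all $i\in P$. Then
$\det M_P=\partial_Pf$.

Given $T\in\mathcal T$, we call $J\subseteq T$ \emph{flat in $T$} if
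$M_{T\setminus J}(a)$ has corank $|J|$. A \emph{replacement} for $J$ is a
set $J'$, disjoint from $T\setminus J$, with
$(T\setminus J)\cup J'\in\mathcal T$.

\begin{lem}\label{lem:flat}
Subsets of flat sets are flat. The replacements for a flat set are the common
bases of a $2\varepsilon$-spread pair of linear matroids.
\end{lem}

\begin{proof}
The matrix $M_T(a)$ is non-singular, and changing one column changes the
corank by at most one. This gives the first statement. Let $J$ be flat in $T$
and put $P=T\setminus J$. By (\ref{eq:cb}), the replacements for $J$ are the
common bases of the kernel pair $(U,V)$ of $M_P$.

Each replacement $J'$ is flat in $P\cup J'$, because $|J'|=|J|$. For
$R\subseteq J'$, the subset $J'\setminus R$ is flat too. Its replacements are
the common bases of $(U/R,V/R)$. They are also the common bases of the kernel
pair of $M_{P\cup R}$. Proposition~\ref{prop:spread}, applied to
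$M_{P\cup R}$, gives the required point in their convex hull.
\end{proof}

The whole of $T$ is usually not flat. It can, however, be cut into flat
pieces, half of which can be replaced at the same time.

\begin{lem}\label{lem:layers}
There is a partition of $E$ into layers $E_\tau$, indexed by integers, such
that the following holds for every $T\in\mathcal T$.
\begin{enumerate}
\item[(a)] Each set $J_\tau\subseteq T\cap E_\tau$ is flat in $T$, and all its
replacements lie in $E_\tau$.
\item[(b)] Replacing such sets $J_\tau$ simultaneously, for all $\tau$ of one
parity, gives a member of $\mathcal T$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\tilde d_i=d_i+a_ic_i$. The columns of $M_T(a)$ form the transversal
$$ B(T)\,=\,\{c_i:i\in T\}\cup\{\tilde d_i:i\notin T\} $$
of the labeled pairs $\{c_i,\tilde d_i\}$. Give each $c_i$ cost $1$ and each
$\tilde d_i$ cost $0$. Then $\mathcal T$ describes the cheapest common bases
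of the linear matroid of these vectors and the partition matroid of the
pairs. Apply (F) to one of them. In each pair, the unchosen element has
$\alpha'$-weight at least that of the chosen one. Transfer the difference to
its $\alpha$-weight. The chosen base remains $\alpha$-minimal, and now
$$ \alpha(\tilde d_i)=\pi_i,\qquad\alpha(c_i)=\pi_i+1 $$
for some integers $\pi_i$. Since $B(T)$ has weight $\sum_i\pi_i+|T|$, we see
that $T\in\mathcal T$ if and only if $B(T)$ is an $\alpha$-minimal base of
the linear matroid.

Set $E_\tau=\{i:\pi_i=\tau\}$, and let $W_\tau$ be the span of all vectors of
weight $\le\tau$. Then $T\in\mathcal T$ if and only if, for every $\tau$,
\begin{equation}\label{eq:graded}
 \{c_i:i\in T\cap E_{\tau-1}\}\cup\{\tilde d_i:i\in E_\tau\setminus T\}
 \ \hbox{ is a basis of }\ W_\tau/W_{\tau-1}.
\end{equation}
For $T\in\mathcal T$ and $i\in J_\tau$, the vector $\tilde d_i\in W_\tau$ is
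spanned by the members of $B(T)$ of weight $\le\tau$. These include no $c_j$
with $j\in J_\tau$, so $J_\tau$ is flat. Moreover,
$\dim W_\tau=|\{i:\pi_i<\tau\}|+|E_\tau\setminus T|$. Thus $|T\cap E_\tau|$
is the same for all $T\in\mathcal T$, and (a) follows. Each condition
(\ref{eq:graded}) involves only one even layer and one odd layer. This
proves (b).
\end{proof}

We now come to the main step. Set $\ell=\lceil8\log(27\nu)\rceil$, so that
$\ell=\Theta(\log\log n)$.

\begin{prop}\label{prop:square}
Let $h$ and $s$ be integers with $\ell\le h<s\le\nu$. From a $2^{-s}$-good
curve of degree at most $D$, one obtains a $2^{-2(s-h)}$-good curve of degree
at most $D^2\cdot2^{272\,s^2/h}$.
\end{prop}

\begin{proof}
Let $a$ be the given curve, and put
$$ \varepsilon=2^{-s},\qquad q=2^{s-h},\qquad g=\lceil16s/h\rceil,\qquad
\mathcal S=\mathcal S(q,2q\varepsilon). $$
The list $\mathcal S$ has at most $(2^s\nu)^3\le2^{6s}$ members. Let $M$ be
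as above and $m=|E|$. We claim that there are $T\in\mathcal T$ and a union
$S$ of $2g$ members of $\mathcal S$ such that
\begin{equation}\label{eq:goal}
 |T\setminus S|\le\varepsilon^2m\qquad\hbox{and}\qquad|S\cap E|\le4gm/q .
\end{equation}

Start with any $T\in\mathcal T$ and $S=\emptyset$. One step goes as follows.
Fix a parity, and put $J_\tau=(T\cap E_\tau)\setminus S$ for all $\tau$ of
that parity. Draw $S'$ from $\mathcal S$, and choose replacements $J'_\tau$
minimizing $|J'_\tau\setminus S'|$. By Lemmas~\ref{lem:flat}
and~\ref{lem:layers} and Proposition~\ref{prop:exact},
$$ \EE\sum_\tau|J'_\tau\setminus S'|\,\le\,
11\,\nu\,2^{(1-h)/4}\sum_\tau|J_\tau|\,\le\,
\tfrac12\cdot2^{-h/8}\sum_\tau|J_\tau| . $$
The last inequality uses $2^{h/8}\ge27\nu$. We also have
$\EE\,|S'\cap E|=m/q$. By Markov's inequality, there is an $S'$ for which
neither quantity exceeds twice its expectation. We add this $S'$ to $S$ and
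carry out all the replacements, as Lemma~\ref{lem:layers}(b) permits.

Such a step multiplies the number of elements of $T\setminus S$ in layers of
the chosen parity by at most $2^{-h/8}$. It does not increase that number in
the other layers. After $g$ steps for each parity we have
$|T\setminus S|\le2^{-gh/8}m\le\varepsilon^2m$. Each step adds at most
$2m/q$ elements to $S\cap E$. This proves (\ref{eq:goal}).

The matrix $M(a(t)+x_{S\cup T})$ is non-singular, since the monomial
$\prod_{i\in T}x_i$ occurs in its determinant. Hence $M(a(t)+x_S)$ has corank
at most $|T\setminus S|$. The latter matrix is a pencil over the field $k(t)$
in the variables $S\cap E$. We substitute a second copy $a(z)$ of our curve
for these variables. It follows that the corank of $M$ at $a(t)+a(z)_S$ is at
most
$$ |T\setminus S|+\varepsilon\,|S\cap E|\,\le\,(1+4g\,2^h)\,\varepsilon^2m . $$

Apply Lemma~\ref{lem:merge} with $K=2^{2s}$ to the list of all unions of $2g$
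members of $\mathcal S$. The new curve is $(3+4g2^h)\varepsilon^2$-good.
Since $g\le17s/h\le17\nu$, we have $3+4g2^h\le8g2^h\le2^{2h}$. The degree is
at most $2^{12gs+4s}D^2\le2^{272s^2/h}D^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $s_0=\ell^2$. Starting from the zero curve, we apply
Proposition~\ref{prop:start} a total of $O(\ell^2)$ times. Each application
multiplies the degree bound by $2^{O(\ell^2)}$. We get a $2^{-s_0}$-good
curve of degree at most $D_0=2^{O(\ell^4)}$.

Suppose we have a $2^{-s_j}$-good curve of degree at most $D_j$, with
$s_0\le s_j\le\nu$. Apply Proposition~\ref{prop:square} with
$h=\lceil s_j/\ell\rceil$. As $\ell\le h\le2s_j/\ell$, the new parameters
satisfy
$$ 2(1-2/\ell)\,s_j\,\le\, s_{j+1}\,\le\,2s_j,\qquad
\log D_{j+1}\,\le\,2\log D_j+272\,\ell s_j . $$
For the ratios $\rho_j=(\log D_j)/s_j$ this gives
$$ \rho_{j+1}\,\le\,(\rho_j+136\,\ell)/(1-2/\ell). $$
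We stop at the first $j$ with $s_j>\nu$. Since $s_{j+1}\ge1.8\,s_j$ at every
step, this index satisfies $j\le\ell$. Hence
$\rho_j=O(\rho_0+\ell^2)=O(\ell^2)$ and
$s_j\le\max(\ell^2,2\nu)=O(\log n)$. The final curve therefore has degree
$D\le n^{O((\log\log n)^2)}$. Its loss on any pencil is at most
$2^{-s_j}n<1$, so the loss is zero.

Each curve is obtained from its predecessor by the formula in
Lemma~\ref{lem:merge}, which does not depend on any pencil. The polynomials
$\chi_i$ have coefficients of $O(F\log F)$ bits over a common denominator.
In one step the bit length of the coefficients thus at most doubles, up to an
additive $O(F\log F+\log D)$, while the degree bound is multiplied by at
least $4F$. So the bit length and the running time are polynomial in $n$ and
the degree bound.

Finally, a maximal non-zero minor of $M(a(t))$ has degree at most $nD$.
It cannot vanish at all of $t=0,1,\ldots,nD$.
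\end{proof}

\section{Back to Principal Minors}

\begin{proof}[Proof of Theorem \ref{thm:noether}]
By \cite[Theorem~1 and \S4]{LS}, every point of the projective variety
$\mathcal V_n$ is represented by a non-zero polynomial (\ref{eq:rod}). By
Theorem~\ref{thm:main}, our $nD+1$ linear forms have no common zero on
$\mathcal V_n$. The quotient of the homogeneous coordinate ring by these
forms is then finite-dimensional. By the graded Nakayama lemma, that ring is
a finite module over the subalgebra they generate. This is the first claim.
The second follows by specializing the equations of integral dependence
to $B=I$.
\end{proof}

For the last proof we recall the input from \cite{ACG}. A square matrix $G$
has \emph{property $\mathcal R$} if its off-diagonal entries are non-zero,
and every singular submatrix $G[\{i,j\},\{k,l\}]$ on four distinct indices
lies in a submatrix $G[S,S^c]$ of rank one. Call a diagonal matrix $\Delta$
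\emph{suitable} for $C$ if $C+\Delta$ is invertible and the irreducible
diagonal blocks of its inverse have property $\mathcal R$. The following
facts are established in \cite{ACG}; see \S1.1 and \S1.2 there.
\begin{enumerate}
\item A general diagonal matrix is suitable.
\item Given a suitable $\Delta$ and an oracle for $\det(C+\diag(y))$, a
matrix with the same principal minors as $C$ can be found deterministically
in polynomially many steps.
\item Whether two given matrices have the same principal minors can be
decided deterministically in polynomially many steps.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:learn}]
Among the points of Theorem~\ref{thm:main} we find $x^0$ with $f(x^0)\ne0$.
By (\ref{eq:normal}), it suffices to find a matrix with the same principal
minors as $C$. We can evaluate
$$ \det(C+\diag(y))\,=\,y_1\cdots y_n\,
f(x_1^0+1/y_1,\ldots,x_n^0+1/y_n)/f(x^0), $$
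using interpolation along a line when some $y_i$ is zero.

The irreducible diagonal blocks of $(C+\Delta)^{-1}$ are the inverses of
those of $C+\Delta$. The rank of a submatrix $G[S,S^c]$ is unchanged by
inverting $G$ or by changing its diagonal. Hence suitability depends only on
the non-vanishing of $\det(C+\Delta)$ and on which minors of order one and
two of the inverse are zero. By Jacobi's identity, this is governed by at
most $n^4$ minors of the pencil $C+\diag(y)$. Those that are not identically
zero remain non-zero on our curve, and each has at most $nD$ roots there.
So $\diag(a(j))$ is suitable for more than half of the values
$j=0,1,\ldots,2n^5D$.

We run the procedure of fact~2 for all these $j$, stopping each run at its
step bound. More than half of the runs give a correct output. Using fact~3,
we select an output whose principal minors agree with those from a majority
of the runs.
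\end{proof}

\begin{remark}\label{rem:related}
Several of our tools have well-known ancestors. Sampling in matroids goes
back to Karger \cite{Ka}, and independent sampling from a fractional solution
is used for approximate matroid intersection in \cite{CLSSW}.
Lemma~\ref{lem:moment} combines Forster's isotropic position \cite{Fo} with a
second-moment rank bound, in the spirit of \cite{BDWY}. The thin level in
Proposition~\ref{prop:exact} is found by region growing as in \cite{LR}.
Joining substitutions by interpolation is a device from \cite{SV}, and
raising the rank through low-order terms of a Schur complement appears in
\cite{BJP}. The steps specific to this paper are
Propositions~\ref{prop:exact}, \ref{prop:spread} and~\ref{prop:square}.

Chatterjee, Ghosh, Gurjar, Raj and Thierauf \cite{CGGRT} recently placed
bipartite matching in NC. Their algorithm reads the graph, so it does not
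supply a hitting set. Hitting sets of polynomial size are now known for
polynomials with few partial derivatives and for noncommutative branching
programs \cite{BLM}. For read-once determinants we do not reach polynomial
size. Our recursion has $O(\log\log n)$ rounds, and each adds
$O(\log\log n)$ to the exponent. We also do not treat positive
characteristic, which \cite{GT} does, because Lemma~\ref{lem:moment} uses a
Hermitian metric.
\end{remark}

\end{document}
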